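\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dint}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{\bfseries Iterated $\beta$-Delaunay tessellations and convex hull peeling:\\ Fluctuation bounds and central limit theorems}
\author{Claude}
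\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The construction of the $\beta$-Delaunay tessellation in $\RR^{d-1}$ is iterated by placing each new Poisson process on top of the previous paraboloid hull. For $\beta=0$ this produces the layers of parabolic hull peeling, the local model for the convex hull peeling of random points in $\RR^d$. It is shown that for $d\geq 3$ the height of the $n$th layer deviates from a linear function of $n$ by at most a power of $\log n$, and that for $d=3$ its variance is at least of order $\log n$. For $d=2$ the deviation has exact order $n^{1/4}$ and satisfies a central limit theorem, whose space-time limit solves the additive stochastic heat equation. Thus, the model has the Edwards--Wilkinson fluctuation exponent in every dimension. The proofs rest on a description of peeling as a minimization problem over martingales and on a curvature estimate for deep layers.\\

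\noindent{\bf Keywords:} Beta-Delaunay tessellation, central limit theorem, convex hull peeling, Edwards--Wilkinson class, paraboloid hull process, stochastic geometry, stochastic homogenization\\
{\bf MSC:} 52A22, 60D05, 60F05, 60K35.
\end{abstract}

\section{Introduction}

The $\beta$-Delaunay tessellation $\cD_\beta$ of $\RR^{d-1}$, introduced by Gusakova, Kabluchko and Th\"ale \cite{GKT1}, is built from a Poisson point process in $\RR^{d-1}\times[0,\infty)$ with intensity proportional to $h^\beta\,\dint v\,\dint h$, where $\beta>-1$. One removes from the half-space all translates of the region $\{h<-\|v\|^2\}$ that contain no Poisson point. What remains is the paraboloid hull studied in \cite{CSY,SY}. Its boundary is the graph of a function $u_1$, and its facets project to the cells of $\cD_\beta$. Now take an independent copy of the Poisson process, raise each of its points $(v,h)$ to $(v,u_1(v)+h)$, and form the paraboloid hull again. Repeating this step gives functions $u_1\leq u_2\leq\ldots$, which we call layers, and stationary random tessellations $\cD_{\beta,1}=\cD_\beta,\cD_{\beta,2},\ldots$

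For $\beta=0$ this iteration describes a classical procedure. The convex hull peeling of a finite set in $\RR^d$ removes the vertices of its convex hull, then the vertices of the convex hull of the remaining points, and so on. It is a standard way of ordering multivariate data \cite{Barnett}. Its local model is parabolic hull peeling, in which one homogeneous Poisson process in the half-space is peeled by paraboloid hulls, and the layers obtained in this way have the same joint law as $u_1,u_2,\ldots$ Dalal \cite{Dalal} found the order of the expected number of convex layers of a random sample. Calder and Smart \cite{CS} proved that the layers follow the affine curvature flow. The probabilistic core of their work is a law of large numbers $u_n(0)/n\to\gamma$ for the parabolic model, obtained by a martingale argument which controls the error at the scale $n^{1/2}$, up to logarithmic factors.

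Central limit theorems are known as long as the number of the layer stays fixed. For the first layer they were obtained by stabilization in \cite{CSY,SY}, from mixing properties in \cite{GKT4}, and with optimal rates in \cite{BG}. Calka and Quilan \cite{CQ} proved them for every fixed layer of the peeling in a ball. These methods use a radius of stabilization which grows with the number of the layer. To our knowledge, the order of the fluctuations of deep layers has not been determined in any dimension.

In this paper we determine the fluctuation exponent for all $d\geq2$ and $\beta>-1$. For $d\geq 3$ we prove that
$$
|u_n(0)-\gamma n|\leq(\log n)^C
$$
with probability tending to one faster than any power of $n$ (Theorem \ref{thm:upper}). For $d=3$ a logarithm is necessary, since $\Var u_n(0)\geq c\log n$ (Theorem \ref{thm:lower}). For $d=2$ we prove that
$$
\frac{u_n(0)-\gamma n}{n^{1/4}}\overset{d}{\longrightarrow}\cN(0,\sigma^2),\qquad\sigma^2>0,
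$$
and that the rescaled layers converge jointly to the solution of the stochastic heat equation with additive noise (Theorem \ref{thm:clt}). This is the behaviour of the growth model of Edwards and Wilkinson \cite{EW}. The quadratic term in the slope, which is responsible for Kardar--Parisi--Zhang fluctuations in many other growth models, is absent here because taking convex hulls commutes with adding linear functions.

Our starting point is that $u_n(0)$ is the minimal expected cost of a martingale which visits one point of each of $n$ independent Poisson processes. The influence of a Poisson point is therefore controlled by the probability that the optimal martingale visits it. We show that this martingale spreads like Brownian motion, and the main step is to prove that all layers have almost the same curvature above a polylogarithmic scale. Several ideas are borrowed from other settings. Martingale representations of deterministic curvature flows appear in \cite{ST}. Our first, crude estimate follows the strategy of \cite{CS}. The passage from such an estimate to large-scale regularity, and then to the linearized problem, is modelled on quantitative homogenization \cite{AFK,AS}. The variance lower bound is in the spirit of \cite{NP}. For a linear growth model, the random average process, the same kind of Gaussian limit was found in \cite{BRS}.

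\bigskip

Section \ref{sec:background} contains the notation and the formal definition of the model. In Section \ref{sec:martingales} we introduce the optimal martingales and prove the crude estimate. Section \ref{sec:fine} is devoted to the curvature of the layers and to its consequences for the martingales. The fluctuation bounds are proved in Section \ref{sec:bounds} and the central limit theorem in Section \ref{sec:clt}.

\section{Background material}\label{sec:background}

\subsection{Notation}

We fix $d\geq2$ and $\beta>-1$ and put
$$
q:=d-1,\qquad \varrho:=d+1+2\beta .
$$
Positive constants $c,C$ depend only on $d$ and $\beta$ and may change from line to line. We write $B_r(x)$ for a closed ball in $\RR^q$ and $\|\cdot\|_\infty$ for the supremum norm on $\RR^q$. Cubes are parallel to the axes. We put $Q(x):=\|x\|^2$ and $Q_A(x):=\langle x,Ax\rangle$, where $A$ always denotes a symmetric matrix with $\frac12I\leq A\leq\frac32I$.

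Throughout, $n$ is a large integer. A quantity is \textbf{negligible} if it is $O(n^{-a})$ for every $a>0$. An event holds \textbf{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\prec Y$ or $X=O_\prec(Y)$ if there is a constant $C$ such that $|X|\leq Y(\log n)^C$ w.o.p. These statements, including the exponent $C$, are always uniform in all other parameters, so that polynomially many of them hold simultaneously.

We shall often use the following fact. If $g+\frac32Q$ is convex and $\sup g-\inf g\leq B$, then
\begin{equation}\label{eq:lip}
g\text{ is Lipschitz with constant }\sqrt{6B}.
\end{equation}
Indeed, if $p$ is the gradient of $g$ at a point $x$, then $g(x+p/3)\geq g(x)+\|p\|^2/6$.

\subsection{Description of the model}

Let $\eta_1,\eta_2,\ldots$ be independent Poisson point processes on $\RR^q\times[0,\infty)$ with intensity measure $\mu(\dint v\,\dint h)=c_{d,\beta}h^\beta\,\dint v\,\dint h$. Here $c_{d,\beta}>0$ is the normalizing constant from \cite{GKT1}, whose value plays no role. For a function $f$ on $\RR^q$ define
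\begin{equation}\label{eq:T}
T_kf(x):=\inf\Big\{\sum_i\lambda_i\big(f(v_i)+h_i\big)\colon (v_i,h_i)\in\eta_k,\ \lambda_i\geq0,\ \sum_i\lambda_i=1,\ \sum_i\lambda_iv_i=x\Big\},
\end{equation}
where the sums are finite, and put $T_{k,j}:=T_k\circ\dots\circ T_{j+1}$. These operators are monotone and concave in $f$, and they commute with the addition of affine functions. In particular, they do not increase distances in $\|\cdot\|_\infty$. If $f$ is convex, then $T_kf\geq f$.

Suppose that $f$ is continuous and $f(x)/\|x\|\to\infty$ as $\|x\|\to\infty$. Then only finitely many of the points $(v,f(v)+h)$, $(v,h)\in\eta_k$, lie below any non-vertical hyperplane. Hence the infimum in \eqref{eq:T} is attained, and $T_kf$ is convex, piecewise affine and again of superlinear growth.

We define
$$
H_k:=T_{k,0}Q,\qquad u_k:=H_k-Q,\qquad m_k:=\EE u_k(0).
$$
The map $(v,h)\mapsto(v,h+\|v\|^2)$ turns translates of the standard downward paraboloid into hyperplanes. Therefore the graph of $u_k$ is the boundary of the paraboloid hull of $\{(v,u_{k-1}(v)+h)\colon(v,h)\in\eta_k\}$, and the cells of $\cD_{\beta,k}$ are the domains of linearity of $H_k$.

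For $\beta=0$ the sequence $(u_k)$ has the law of the layers of the parabolic hull peeling of $\eta_1$. This follows from the spatial Markov property of Poisson hulls \cite{LM}: given the first $k$ layers of the peeling, the remaining points form a Poisson process with the original intensity above the $k$th layer. Shifting them down by the height of that layer preserves the Lebesgue measure and so produces an independent copy of $\eta_1$.

Since $Q_A(\cdot+z)-Q_A$ is affine, the random field $T_{k,0}Q_A-Q_A$ is stationary. Moreover,
\begin{equation}\label{eq:scaling}
T_{k,0}Q_A(0)\overset{d}{=}(\det A)^{1/\varrho}\,u_k(0).
\end{equation}
To see this, let $\lambda^\varrho=(\det A)^{-1/2}$. The map $(v,h)\mapsto(\lambda A^{1/2}v,\lambda^2h)$ preserves $\mu$, and $Q(\lambda A^{1/2}v)=\lambda^2Q_A(v)$.

\section{Optimal martingales}\label{sec:martingales}

Let $f$ be continuous and of superlinear growth, and write $f_k:=T_{k,0}f$. For every $k$ and $x$ choose, in a measurable way, a minimizer in the definition \eqref{eq:T} of $T_kf_{k-1}(x)$. If $q=1$, we take the two break points of $f_k$ adjacent to $x$, or $x$ itself if it is a break point. We regard the weights $\lambda_i$ as transition probabilities from $x$ to the points $v_i$. Using these transitions for $k=t,t-1,\ldots,1$, we obtain a Markov chain $X_t=x,X_{t-1},\ldots,X_0$. It is a martingale, which we call the \textbf{optimal martingale} for $f$. We write $\bP$ and $\bE$ for its law and expectation, given the Poisson processes, and $P_{k,j}g(x):=\bE[g(X_j)\,|\,X_k=x]$ for its transition kernels.

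Let $h_k$ be the height of the point of $\eta_k$ used in the step from $X_k$ to $X_{k-1}$. By induction on $k-j$,
\begin{align}
f_k(x)&=\bE\big[h_{j+1}+\dots+h_k+f_j(X_j)\,\big|\,X_k=x\big],\label{eq:value}\\
T_{k,j}(f_j+g)&\leq f_k+P_{k,j}g\qquad\text{for every function }g.\label{eq:key}
\end{align}
The inequality holds because the weights that are optimal for $f_j$ may also be used for $f_j+g$.

We call a continuous function $f$ \textbf{$(\Psi,\omega)$-admissible} if $I\leq\nabla^2\Psi\leq3I$ and $\|f-\Psi\|_\infty\leq\omega$. A point configuration is \textbf{$\ell$-dense} if above every unit cube it has a point of height at most $\ell$. The following lemma is deterministic.

\begin{lemma}\label{lem:apriori}
Let $f$ be $(\Psi,\omega)$-admissible, let $\eta_1,\ldots,\eta_t$ be $\ell$-dense for some $\ell\geq1$, and put $B:=\omega+t\ell$. Then, for $1\leq k\leq t$, $j\geq1$ and $X_t=x$:
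\begin{itemize}
\item[(i)] $-\omega\leq f_k-\Psi\leq\omega+Ck\ell$;
\item[(ii)] $\|X_{k-1}-X_k\|\leq C\sqrt B$;
\item[(iii)] $\bP\big(\max_{0\leq i\leq t}\|X_i-x\|>Cj\sqrt B\big)\leq2^{-j}$;
\item[(iv)] if $\eta_1,\ldots,\eta_t$ are replaced by $\ell$-dense configurations which agree with them above $B_{2Cj\sqrt B}(x)$, then $f_t(x)$ changes by at most $CB2^{-j}$.
\end{itemize}
\end{lemma}

\begin{proof}
The lower bound in (i) holds since $\Psi-\omega$ is convex. For the upper bound choose a point of height at most $\ell$ above each of the $2^q$ unit cubes with a corner at a given point $z$. Their spatial coordinates have $z$ in their convex hull. Hence $T_k\Psi\leq\Psi+C\ell$ by Taylor's formula.

For (ii), let $z=X_k$, let $L$ be an affine minorant of $f_k$ with $L(z)=f_k(z)$, and put $g:=L-\Psi$. By (i) we have $g(z)\geq-\omega$ and $g\leq CB$ on $B_{\sqrt B}(z)$. As $\nabla^2g\geq-3I$, this implies $\|\nabla g(z)\|\leq C\sqrt B$. Every point $(v,h)$ which has positive weight in the minimizer satisfies $L(v)=f_{k-1}(v)+h$, and so $g(v)\geq-\omega$. As $\nabla^2g\leq-I$, it follows that $\|v-z\|\leq C\sqrt B$.

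By \eqref{eq:value} and the martingale property,
$$
\Psi(z)+CB\geq f_k(z)\geq\Psi(z)+\tfrac12\bE\big[\|X_0-z\|^2\,\big|\,X_k=z\big]-\omega
$$
for all $k$ and $z$. By Doob's inequality the chain started from $X_k=z$ leaves $B_{C\sqrt B}(z)$ with probability at most $1/2$. We restart it at the exit time and bound the overshoot by (ii). This gives (iii).

For (iv), let $f'_k$ be the functions obtained from the new configurations. Stop the optimal martingale at the index $\tau$ at which it first leaves $B_{Cj\sqrt B}(x)$, and put $\tau:=0$ if it never does. By (ii), all points used until then also belong to the new configurations. Therefore $f'_t(x)\leq f_t(x)+\bE[(f'_\tau-f_\tau)(X_\tau)]$. Since $f_0'=f_0$, the last term is at most $CB2^{-j}$ by (i) and (iii). The opposite inequality follows by symmetry.
\end{proof}

The proofs of (i) and (ii) are local. If the configurations are $\ell$-dense only within $B_{Ct\sqrt B}(x)$, with $C$ large, they show that the optimal martingale started at $x$ stays in this ball. Consequently, $f_t(x)$ takes the same value for all configurations which agree with the given ones above this ball.

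This allows us to work on a torus. \emph{In the lemmas, propositions and proofs below, unless stated otherwise, each $\eta_k$ is replaced by the periodic extension of its restriction to $[-n^3/2,n^3/2)^q\times[0,\infty)$, and all layer indices are at most $n$.} The word periodic always refers to the period $n^3$. The numbers $m_k$ and the statements of the theorems refer to the original model. The periodic processes are again stationary. By the formula for void probabilities and a union bound, for $r\in[1/n,1]$,
\begin{equation}\label{eq:dense}
\text{above every cube of side $r$, each $\eta_k$ has a point of height }O_\prec\big(r^{-q/(\beta+1)}\big).
\end{equation}
In particular, Lemma \ref{lem:apriori} applies with $\ell\prec1$, and w.o.p.\ the values $T_{k,0}Q_A(x)$ with $\|x\|\leq n$ are the same in both models. Applying (i) with the smallest possible random value of $\ell$, we see that these values have $L^p$-norms of polynomial size in $n$, for every $p$. The same holds for $\|u_k\|_\infty$ in the periodic model. Hence events of negligible probability contribute negligibly to all moments, and the moments in the two models differ by negligible amounts. We use this without further comment.

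\begin{lemma}\label{lem:quadratic}
The limit $\gamma:=\lim_{t\to\infty}m_t/t$ exists and is positive. There is $\delta\in(0,1/2)$ such that, for $1\leq t\leq n$,
$$
\big\|T_{t,0}Q_A-Q_A-\gamma t(\det A)^{1/\varrho}\big\|_\infty\prec t^{1-\delta}.
$$
\end{lemma}

\begin{proof}
Define $\delta$ by $\frac12-\delta=\delta q/(\beta+1)$ and put $f_k:=T_{k,0}Q_A$. We condition on the event that \eqref{eq:dense} holds for $r=1$ and for $r=t^{-\delta}$. This keeps $\eta_1,\ldots,\eta_t$ independent. By Lemma \ref{lem:apriori}(i) and \eqref{eq:lip}, the functions $f_k-Q_A$, $k\leq t$, are Lipschitz with constant $O_\prec(\sqrt t)$. Using the $2^q$ cubes of side $r=t^{-\delta}$ with a corner at a given point, we obtain
$$
0\leq T_kf_{k-1}-f_{k-1}\prec r\sqrt t+r^{-q/(\beta+1)}=2t^{1/2-\delta}.
$$
Hence a change of $\eta_k$ changes $f_k$, and thus $f_t$, by $O_\prec(t^{1/2-\delta})$ in the supremum norm. The bounded differences inequality \cite{McD} and \eqref{eq:scaling} now give
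\begin{equation}\label{eq:crude}
\big\|f_t-Q_A-m_t(\det A)^{1/\varrho}\big\|_\infty\prec t^{1-\delta},
\end{equation}
first at a fixed point, and then everywhere by periodicity, the Lipschitz bound and a union bound over a grid.

In the original model, \eqref{eq:key} gives $H_{s+t}\leq T_{s+t,s}Q+Pu_s$ with a kernel $P$ that is independent of $u_s$. Hence $m_{s+t}\leq m_s+m_t$, so that $\gamma$ exists and
\begin{equation}\label{eq:telescope}
0\leq m_t-\gamma t=\sum_{j=0}^\infty2^{-j-1}\big(2m_{2^jt}-m_{2^{j+1}t}\big).
\end{equation}
In the periodic model with $n=2t$, monotonicity gives $H_{2t}\geq T_{2t,t}Q+\inf u_t$, and therefore
\begin{equation}\label{eq:super}
2m_t-m_{2t}\leq\EE\|u_t-m_t\|_\infty+C.
\end{equation}
By \eqref{eq:crude}--\eqref{eq:super} we have $m_t-\gamma t\leq Ct^{1-\delta}(\log 3t)^C$, which proves the estimate.

It remains to show that $\gamma>0$. We work in the original model. A \textbf{path} consists of one point $(v_k,h_k)\in\eta_k$ for each $k\leq t$. Its cost is $\sum_k(h_k+\|v_k-v_{k+1}\|^2)$, where $v_{t+1}:=0$. By \eqref{eq:value} and the orthogonality of martingale increments, $u_t(0)$ is an average of costs of paths. For $\lambda>0$ the expected number of paths of cost at most $t/\lambda$ is bounded by
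$$
e^t\Big(\int e^{-\lambda(h+\|v\|^2)}\,\mu(\dint v\,\dint h)\Big)^t=(C\lambda^{-\varrho/2})^t.
$$
For large $\lambda$ this is at most $1/2$, and hence $m_t\geq t/(2\lambda)$.
\end{proof}

\section{Fine estimates for the layers and the optimal martingales}\label{sec:fine}

Put
$$
\nu:=\frac{\gamma}{2\varrho}
$$
and let $G_t=e^{\nu t\Delta}$ be the convolution with the centred Gaussian distribution with covariance matrix $2\nu tI$. We first show that small smooth perturbations of $Q$ evolve approximately by the heat equation.

\begin{lemma}\label{lem:smooth}
Let $\varphi$ be a deterministic smooth periodic function with $\|\nabla^2\varphi\|_\infty\leq1$. Then, for $1\leq t\leq n$,
$$
\big\|T_{t,0}(Q+\varphi)-Q-\gamma t-G_t\varphi\big\|_\infty\prec t^{1-\delta}+t\|\nabla^2\varphi\|_\infty^2+t^{3/2}\|\nabla^3\varphi\|_\infty .
$$
\end{lemma}

\begin{proof}
Fix $x$ and let $\varphi_x$ be the second-order Taylor polynomial of $\varphi$ at $x$. Both $Q+\varphi$ and $Q+\varphi_x$ are admissible with $\omega=0$. By Lemma \ref{lem:apriori}(iii), their optimal martingales started at $x$ satisfy $\bE\|X_0-x\|^3\prec t^{3/2}$. Applying \eqref{eq:key} with each of the two functions in the role of $f$, we get
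$$
T_{t,0}(Q+\varphi)(x)-T_{t,0}(Q+\varphi_x)(x)\prec t^{3/2}\|\nabla^3\varphi\|_\infty .
$$
Up to an affine function, $Q+\varphi_x$ equals $Q_A$ with $A=I+\frac12\nabla^2\varphi(x)$. We apply Lemma \ref{lem:quadratic} and the expansions
\begin{align*}
\gamma(\det A)^{1/\varrho}&=\gamma+\nu\Delta\varphi(x)+O(\|\nabla^2\varphi\|_\infty^2),\\
G_t\varphi(x)&=\varphi(x)+\nu t\Delta\varphi(x)+O(t^{3/2}\|\nabla^3\varphi\|_\infty).
\end{align*}
This proves the estimate at $x$. The periodic functions $T_{t,0}(Q+\varphi)-Q-\varphi$ and $G_t\varphi-\varphi$ are Lipschitz with constant $O_\prec(\sqrt t)$, so a union bound over a grid completes the proof.
\end{proof}

If Lemma \ref{lem:smooth} is simply iterated, its errors add up. We prevent this by moving, at regular intervals, a small fraction of the accumulated error into the smooth part, where the heat flow damps its curvature. The result is the main estimate of this paper.

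We allow slightly more general initial functions than $Q$, because they are needed in Section \ref{sec:clt}. For the rest of this section,
\begin{equation}\label{eq:data}
f=Q+\theta\tilde u,\qquad f_k=T_{k,0}f,
\end{equation}
where $\theta\in[0,1]$ is deterministic and $\tilde u$ is a copy of one of $u_0,\ldots,u_n$ which is independent of $\eta_1,\ldots,\eta_n$. Note that $f$ is convex.

\begin{proposition}\label{prop:regularity}
There is a constant $C_0$ with the following property. Let $\omega$ be an integer with $(\log n)^{C_0}\leq\omega\leq n$ and put $\kappa:=\omega^{-\delta/4}$. Then w.o.p.\ there are smooth periodic functions $\varphi_0,\ldots,\varphi_n$ such that, for $0\leq k\leq n$,
$$
\|f_k-Q-\gamma k-\varphi_k\|_\infty\leq\omega,\qquad\|\nabla^2\varphi_k\|_\infty\leq C\kappa\log n,\qquad\|\nabla^3\varphi_k\|_\infty\leq C\kappa\omega^{-1/2}.
$$
\end{proposition}

\begin{proof}
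If $f=Q$, we start with $\varphi_0:=0$. Once this case is proved, we can apply it to $\tilde u$ and obtain a suitable $\varphi_0$ for the general case. The argument below covers both cases. We take $C_0$ so large that $\kappa\log n\to0$.

Suppose that $\varphi_k$ has been constructed for $k=j\omega$ and depends only on $f,\eta_1,\ldots,\eta_k$. The error $w_j:=f_k-Q-\gamma k-\varphi_k$ satisfies $\|w_j\|_\infty\leq\omega$. Since $f_k$ is convex, \eqref{eq:lip} shows that $w_j$ is Lipschitz with constant $C\sqrt\omega$. Let $\bar w_j$ be the convolution of $w_j$ with a standard mollifier of radius $c\sqrt\omega$. For small $c$ we have
\begin{equation}\label{eq:mollify}
\|w_j-\bar w_j\|_\infty\leq\omega/2,\qquad\|\nabla^iG_s\bar w_j\|_\infty\leq C\omega(\omega+s)^{-i/2}\quad(s\geq0,\ i=2,3).
\end{equation}
Put $\psi_j:=\varphi_k+\kappa\bar w_j$. From $w_j-\kappa\bar w_j=(1-\kappa)w_j+\kappa(w_j-\bar w_j)$ we obtain
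\begin{equation}\label{eq:gain}
\|f_k-Q-\gamma k-\psi_j\|_\infty\leq\omega-\kappa\omega/2.
\end{equation}
We define $\varphi_{k+s}:=G_s\psi_j$ for $1\leq s\leq\omega$. By construction,
$$
\psi_j=G_k\varphi_0+\kappa\sum_{i=0}^jG_{(j-i)\omega}\bar w_i .
$$
Thus \eqref{eq:mollify} yields
$$
\|\nabla^2\psi_j\|_\infty\leq\|\nabla^2\varphi_0\|_\infty+C\kappa\log n,\qquad\|\nabla^3\psi_j\|_\infty\leq\|\nabla^3\varphi_0\|_\infty+C\kappa\omega^{-1/2},
$$
with constants independent of $j$. The same bounds hold for $G_s\psi_j$.

We split the layers $k+1,\ldots,k+s$ into at most $\lceil\sqrt\omega\rceil$ blocks of length at most $\lceil\sqrt\omega\rceil$. Since $\psi_j$ is independent of these layers, Lemma \ref{lem:smooth} applies conditionally to each block, with the appropriate $G_{s'}\psi_j$ in the role of $\varphi$. The operators $T_i$ do not increase distances, so the errors add up to
$$
\big\|T_{k+s,k}(Q+\psi_j)-Q-\gamma s-G_s\psi_j\big\|_\infty\prec\sqrt\omega\,\big(\omega^{(1-\delta)/2}+\kappa^2\omega^{1/2}+\kappa\omega^{1/4}\big)\leq3\kappa^2\omega .
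$$
The power of $\log n$ in this bound does not depend on $\omega$. If $C_0$ is large, the left-hand side is therefore at most $\kappa\omega/2$ w.o.p. Together with \eqref{eq:gain} this gives $\|f_{k+s}-Q-\gamma(k+s)-\varphi_{k+s}\|_\infty\leq\omega$ and completes the induction.
\end{proof}

In particular, w.o.p.\ every $f_k$ is $(Q+\gamma k+\varphi_k,\omega)$-admissible. We take $\omega=\lceil(\log n)^{C_0}\rceil$ and apply Lemma \ref{lem:apriori} to a single layer. This gives
\begin{equation}\label{eq:onestep}
\|f_k-f_{k-1}\|_\infty\prec1,\qquad\|X_{k-1}-X_k\|\prec1,
\end{equation}
where the second bound holds simultaneously for all possible steps. Next we compute the covariance of the optimal martingale over a block of layers.

\begin{lemma}\label{lem:covariance}
Let $\omega$ and $\kappa$ be as in Proposition \ref{prop:regularity}, put $\tau:=\lceil\omega/\kappa\rceil$ and let $k+\tau\leq n$. Then
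$$
\sup_x\Big\|\bE\big[(X_k-x)(X_k-x)^{\top}\,\big|\,X_{k+\tau}=x\big]-2\nu\tau I\Big\|\prec\tau\sqrt\kappa .
$$
\end{lemma}

\begin{proof}
Put $\kappa':=C\kappa\log n$. By Proposition \ref{prop:regularity}, for every $x$ there is an affine function $L$ with
$$
L(z)-\omega+(1-\kappa')\|z-x\|^2\leq f_k(z)\leq L(z)+\omega+(1+\kappa')\|z-x\|^2,\qquad z\in\RR^q.
$$
Fix a unit vector $e$, put $g(z):=\langle e,z-x\rangle^2$ and let $\lambda=\pm\sqrt\kappa$. We use monotonicity and apply Lemma \ref{lem:quadratic} with $A=(1+\kappa')I$ and with $A=(1-\kappa')I+\lambda ee^\top$. Since $\omega\leq\kappa\tau$ and $\tau^{-\delta}\leq\kappa$, this gives, uniformly in $x$,
\begin{align*}
f_{k+\tau}(x)&\leq L(x)+\gamma\tau+O_\prec(\kappa\tau),\\
T_{k+\tau,k}(f_k+\lambda g)(x)&\geq L(x)+\gamma\tau+2\nu\tau\lambda-O_\prec(\kappa\tau).
\end{align*}
By \eqref{eq:key} it follows that $\lambda P_{k+\tau,k}g(x)\geq2\nu\tau\lambda-O_\prec(\kappa\tau)$. The two signs of $\lambda$ yield $P_{k+\tau,k}g(x)=2\nu\tau+O_\prec(\tau\sqrt\kappa)$. Finitely many directions $e$ determine the matrix.
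\end{proof}

\begin{lemma}\label{lem:kernel}
The optimal martingale for \eqref{eq:data} has the following properties.
\begin{itemize}
\item[(i)] For $0\leq j\leq k\leq n$ we have $\sup_{x,z}P_{k,j}(x,B_1(z))\prec(k-j+1)^{-q/2}$.
\item[(ii)] Let $q=1$. There is $\delta_1\in(0,1/4)$ such that, for $\sqrt n\leq s\leq n$, w.o.p.\ the Kolmogorov distance between $P_{s,0}(x,\cdot)$ and $\cN(x,2\nu s)$ is at most $n^{-\delta_1}$ for all $x$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\omega,\kappa,\tau$ be as in Lemma \ref{lem:covariance}. Let $Y$ be the increment of the martingale over a block of $\tau$ layers, divided by $\sqrt{2\nu\tau}$. By Lemma \ref{lem:covariance} and Lemma \ref{lem:apriori}(iii) there is $\Lambda=(\log n)^C\geq(\log n)^3$, with $C$ independent of $\omega$, such that w.o.p., for every block and every starting point,
\begin{equation}\label{eq:increments}
\bE Y=0,\qquad\|\bE YY^\top-I\|\leq\Lambda\sqrt\kappa,\qquad\bP(\|Y\|>i\Lambda)\leq2^{-i}\quad(i\geq1).
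\end{equation}

For (i) we take $\omega=\lceil(\log n)^{C_1}\rceil$, with $C_1\geq C_0$ so large that $\kappa\leq\Lambda^{-6}$. Then $\tau\prec1$, and by the Markov property we may assume that $k-j=J\tau$ for an integer $J$. Put $g_s(y):=s^{-q/2}e^{-\|y\|^2/(2s)}$, so that $g_{s+1}(y)=\EE g_s(y+N)$ for a standard Gaussian vector $N$. We claim that, for $s\geq s_0:=\Lambda^8$ and all $y$,
\begin{equation}\label{eq:barrier}
\bE g_s(y+Y)\leq\big(1+C\Lambda^2\sqrt\kappa\,s^{-1}+C\Lambda^4s^{-3/2}\big)g_{s+1}(y)+\varepsilon_n
\end{equation}
with negligible $\varepsilon_n$. Values of $Y$ or $N$ of norm larger than $\Lambda(\log n)^2$ contribute only to $\varepsilon_n$. If $\|y\|\geq\sqrt s\log n$, the left-hand side is therefore negligible. Otherwise,
$$
\|\nabla^ig_s\|\leq C\Big(\frac{\log n}{\sqrt s}\Big)^ig_{s+1}(y)\qquad\text{on }B_{\Lambda(\log n)^2}(y),\quad i\leq3.
$$
Then \eqref{eq:barrier} follows from \eqref{eq:increments} by comparing the second-order Taylor expansions of $g_s(y+Y)$ and $g_s(y+N)$.

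The product of the factors in \eqref{eq:barrier} over $s=s_0,s_0+1,\ldots,s_0+n$ is bounded. Iterating \eqref{eq:barrier} over the $J$ blocks, we get
$$
\bE\Big[g_{s_0}\Big(\frac{X_j-z}{\sqrt{2\nu\tau}}\Big)\,\Big|\,X_k=x\Big]\leq C(J+s_0)^{-q/2}.
$$
The integrand is at least $cs_0^{-q/2}$ when $X_j\in B_1(z)$, which proves (i).

For (ii) we take $\omega=\lceil n^{1/8}\rceil$, so that $\tau\leq n^{1/4}$. The martingale runs through $J\geq n^{1/4}/2$ full blocks and one shorter block, whose increment has first absolute moment $O_\prec(\sqrt\tau)$. Let $\phi$ be a function whose first three derivatives are bounded by $C\rho^{-3}$. We replace the block increments one at a time by Gaussian ones, as in Lindeberg's proof of the central limit theorem. By \eqref{eq:increments} this gives
$$
\bE\,\phi\big((X_0-x)/\sqrt{2\nu s}\,\big)-\EE\phi(N)\prec\rho^{-3}\big(\sqrt\kappa+J^{-1/2}\big).
$$
Smoothing the indicator of a half-line at scale $\rho$ adds an error $O(\rho)$. It remains to choose $\rho$ as a small negative power of $n$.
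\end{proof}

\section{Fluctuation bounds in all dimensions}\label{sec:bounds}

Put $r_t:=t^{1/4}$ if $d=2$ and $r_t:=1$ if $d\geq3$.

\begin{theorem}\label{thm:upper}
Let $d\geq2$ and $\beta>-1$. There is a constant $C=C(d,\beta)$ such that, for all $a>0$ and $p\geq1$, as $n\to\infty$,
$$
\PP\big(|u_n(0)-\gamma n|>r_n(\log n)^C\big)=O(n^{-a}),\qquad\big(\EE|u_n(0)-\gamma n|^p\big)^{1/p}=O\big(r_n(\log n)^C\big).
$$
\end{theorem}

\begin{proof}
Let $t\leq n$ and $F:=u_t(0)$. We divide the period cell into unit cubes. Then $F$ is a function of polynomially many independent variables, namely the restrictions of $\eta_1,\ldots,\eta_t$ to the columns above these cubes. Let $F'_{k,z}$ be the value of $F$ after $\eta_k$ has been resampled above the cube with centre $z$, and let $H_k'$ be the resulting version of $H_k$. By \eqref{eq:key},
$$
F'_{k,z}-F\leq P_{t,k}(H_k'-H_k)(0).
$$
We have $H_k'(x)\leq H_k(x)$ unless the optimal step from $x$ uses a point above the resampled cube or one of its periodic copies. By \eqref{eq:onestep}, such an $x$ is within distance $O_\prec(1)$ of one of these cubes, and $H'_k-H_k\leq H_k'-H_{k-1}\prec1$ everywhere.

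Put $s:=t-k+1$. By Lemma \ref{lem:kernel}(i), the measure $P_{t,k}(0,\cdot)$ gives mass $O_\prec(s^{-q/2})$ to each unit ball. By Proposition \ref{prop:regularity} and Lemma \ref{lem:apriori}(iii), it gives negligible mass to the complement of a centred ball of radius $O_\prec(\sqrt s)$. Since $F$ and $F'_{k,z}$ play symmetric roles, we conclude that w.o.p.
$$
|F-F'_{k,z}|\leq c_{k,z}:=\begin{cases}s^{-q/2}(\log n)^C&:\|z\|\leq\sqrt s\,(\log n)^C\\ n^{-3d}&:\text{otherwise.}\end{cases}
$$
These constants satisfy
$$
\sum_{k,z}c_{k,z}^2\prec\sum_{s=1}^ts^{-q/2}\prec r_t^2 .
$$

We enumerate the pairs $i=(k,z)$ and let $(\cF_i)$ be the filtration generated by the corresponding variables. Then $F-\EE F=\sum_i\EE[F-F_i'\,|\,\cF_i]$. The truncated terms
$$
\EE\big[(F-F_i'){\bf 1}(|F-F_i'|\leq c_i)\,\big|\,\cF_i\big]
$$
are still martingale differences, because the integrand changes its sign when the $i$th variable is exchanged with its copy. By Azuma's inequality their sum is $O_\prec(r_t)$. The remainder has negligible $L^1$-norm. By stationarity, \eqref{eq:lip} and a union bound over a grid, we arrive at
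\begin{equation}\label{eq:sup}
\|u_t-m_t\|_\infty\prec r_t,\qquad 1\leq t\leq n.
\end{equation}
Now \eqref{eq:telescope} and \eqref{eq:super} give $0\leq m_t-\gamma t\leq Cr_t(\log 3t)^C$, and the theorem follows.
\end{proof}

For $d=2$ and $d=3$ the next result matches the upper bound up to logarithmic factors, and it shows that the fluctuations diverge.

\begin{theorem}\label{thm:lower}
Let $\beta>-1$. For large $n$ we have $\Var u_n(0)\geq c\sqrt n$ if $d=2$, and $\Var u_n(0)\geq c\log n$ if $d=3$.
\end{theorem}

\begin{proof}
Consider the first $t$ steps of the optimal martingale for $Q$ started at $X_n=0$, where $\sqrt n\leq t\leq n$. By Proposition \ref{prop:regularity}, $H_{n-t}$ is $(\Psi,\omega)$-admissible for some $\Psi$ and some $\omega\prec1$. The function $\Psi$ is bounded above by its tangent at $0$ plus $\frac32Q$. Hence Lemma \ref{lem:quadratic} shows that $H_n(0)\leq\Psi(0)+Ct$ w.o.p. By \eqref{eq:value} and $\nabla^2\Psi\geq I$ we then have
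$$
\bE\sum_{k=n-t+1}^n\big(h_k+\|X_{k-1}-X_k\|^2\big)\leq Ct .
$$
By the inequalities of Markov and Doob there is a constant $K$ such that, with $\bP$-probability at least $1/2$, these $t$ steps form a path of cost at most $Kt$ which stays in $B_{K\sqrt t}(0)$.

On such a path at most $t/4$ heights exceed $4K$. The expected number of paths of cost at most $Kt$ with at least $t/4$ heights below $b$ is at most $e^{Kt}C^tb^{(\beta+1)t/4}$, by the computation in the proof of Lemma \ref{lem:quadratic}. We fix $b\in(0,1)$ so that this is at most $2^{-t}$. Consequently, w.o.p.,
\begin{equation}\label{eq:many}
\bE\,\#\big\{n-t<k\leq n\colon h_k\in[b,4K],\ \|X_{k-1}\|\leq K\sqrt t\,\big\}\geq t/4.
\end{equation}

In the following sums, $t$ runs through the powers of $2$ in $[\sqrt n,n]$. Put
$$
S:=\sum_tt^{1-q/2},\qquad a_k(v):=S^{-1/2}\sum_tt^{-q/2}\,{\bf 1}\big(n-t<k\leq n,\ \|v\|\leq K\sqrt t\,\big).
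$$
Then $\sum_k\int a_k^2\,\dint v\leq C$ and $\max_k\|a_k\|_\infty\to0$. Let $\phi\geq0$ be smooth, with compact support in $(0,\infty)$, and equal to $1$ on $[b,4K]$. We lower each point $(v,h)$ of $\eta_k$ in the period cell to $(v,h-a_k(v)\phi(h))$. Let $\widetilde F$ be the resulting value of $F=u_n(0)$. The old optimal martingale can still be used, so $\widetilde F\leq F$, and \eqref{eq:many} gives $\widetilde F\leq F-\sqrt S/4$ w.o.p.

The lowered points form Poisson processes with intensity measures $(1+g_k)\mu$. Here $|g_k(v,h)|\leq Ca_k(v)$, and $g_k$ vanishes for $h$ outside a fixed compact set. The density $W$ of their joint law with respect to the original law satisfies $\EE W^2=\exp(\sum_k\int g_k^2\,\dint\mu)\leq C$. Therefore
$$
c\sqrt S\leq\EE F-\EE\widetilde F=-\Cov(F,W)\leq C\sqrt{\Var F}.
$$
Finally, $S$ has order $\sqrt n$ for $q=1$ and order $\log n$ for $q=2$.
\end{proof}

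\section{Central limit theorems}\label{sec:clt}

In this section $d=2$, except in Corollary \ref{cor:depth} and Remark \ref{rem:open}. We write $p_t$ for the density of $\cN(0,2\nu t)$.

\begin{theorem}\label{thm:clt}
Let $d=2$ and $\beta>-1$. There is a constant $\chi>0$ such that, as $n\to\infty$, the finite-dimensional distributions of
$$
n^{-1/4}\big(u_{\lfloor nt\rfloor}(x\sqrt n)-\gamma nt\big),\qquad t\geq0,\ x\in\RR,
$$
converge to those of the centred Gaussian field $Z$ with
$$
\Cov\big(Z(t,x),Z(t',x')\big)=\chi\int_0^{\min(t,t')}p_{t+t'-2r}(x-x')\,\dint r .
$$
Moreover, with $\sigma^2:=\chi/\sqrt{2\pi\nu}$ and some $c>0$,
$$
\Var u_n(0)=\sigma^2\sqrt n+O(n^{1/2-c}),\qquad m_n=\gamma n+O(n^{1/4-c}),\qquad m_n-m_{n-1}=\gamma+O(n^{-c}).
$$
\end{theorem}

\begin{remark}
The field $Z$ is the solution of $\partial_tZ=\nu\partial_x^2Z+\sqrt\chi\,\dot W$ with $Z(0,\cdot)=0$, where $\dot W$ is space-time white noise.
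\end{remark}

The proof needs two lemmas. The first one is special to the line.

\begin{lemma}\label{lem:tv}
Let $P=P_{k,j}$ be a transition kernel of an optimal martingale and let $d_K$ denote the Kolmogorov distance. Then, for all bounded $g$ and all $x,y\in\RR$,
$$
|Pg(x)-Pg(y)|\leq2\|g\|_\infty\,d_K\big(P(x,\cdot),P(y,\cdot)\big).
$$
\end{lemma}

\begin{proof}
Let $x<y$ and let $E_j$ be the difference of the distribution functions of $P_{k,j}(x,\cdot)$ and $P_{k,j}(y,\cdot)$. Then $E_k={\bf 1}_{[x,y)}$. If $a<b$ are consecutive break points of $f_j$, the chain moves from $z\in[a,b]$ to $a$ with probability $(b-z)/(b-a)$, and otherwise to $b$. Hence on $[a,b)$ the function $E_{j-1}$ equals the mean value of $E_j$ over this interval. Averaging over a partition into intervals preserves unimodality. So $E_j$ is non-negative and unimodal, and its total variation is $2\max E_j$.
\end{proof}

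The second lemma says that the centred layers $\xi_k:=u_k-m_k$ satisfy a linear recursion, up to an error of smaller order than their fluctuations.

\begin{lemma}\label{lem:linear}
There is $\delta_2>0$ with the following property. Let $s\geq\sqrt n$ and $k+s\leq n$, and put $U:=T_{k+s,k}Q-Q$. Then
$$
\|u_{k+s}-U-m_k-G_s\xi_k\|_\infty\prec n^{1/4-\delta_2}.
$$
\end{lemma}

\begin{proof}
Let $P^\theta$ be the kernel of the optimal martingale for $Q+\theta u_k$ through the layers $k+s,\ldots,k+1$. The function $\theta\mapsto T_{k+s,k}(Q+\theta u_k)(x)$ is concave, and $P^\theta u_k(x)$ is a supergradient by \eqref{eq:key}. Therefore
\begin{equation}\label{eq:interpolation}
u_{k+s}=U+m_k+\int_0^1P^\theta\xi_k\,\dint\theta .
\end{equation}
Each function $Q+\theta u_k$ is of the form \eqref{eq:data}. By Fubini's theorem and Markov's inequality, w.o.p.\ the conclusion of Lemma \ref{lem:kernel}(ii) holds for $P^\theta$ for all $\theta$ outside a set of measure at most $1/n$. With Lemma \ref{lem:tv} we obtain, uniformly in $x$ and $y$,
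\begin{equation}\label{eq:modulus}
(u_{k+s}-U)(x)-(u_{k+s}-U)(y)\prec\|\xi_k\|_\infty\Big(n^{-\delta_1}+\frac{|x-y|}{\sqrt s}\Big).
\end{equation}

Put $\varepsilon:=\delta_1/2$. We claim that, for every $j\leq n$,
\begin{equation}\label{eq:holder}
\sup_{|x-y|\leq n^{1/2-\varepsilon}}|\xi_j(x)-\xi_j(y)|\prec n^{(1-\varepsilon)/4}.
\end{equation}
For $j\leq\lceil n^{1-\varepsilon}\rceil$ this follows from \eqref{eq:sup}. For larger $j$ we apply \eqref{eq:modulus} to the last $\lceil n^{1-\varepsilon}\rceil$ layers up to $j$, and we bound both the centred initial layer and the oscillation of $U$ by \eqref{eq:sup}.

We return to the given $k$ and $s$ and fix $x$. Divide $[x-\sqrt n\log n,x+\sqrt n\log n]$ into $O_\prec(n^\varepsilon)$ intervals of length at most $n^{1/2-\varepsilon}$. On each of them $\xi_k$ is constant up to the error in \eqref{eq:holder}. For $\theta$ outside the exceptional set, the masses which $P^\theta(x,\cdot)$ and $\cN(x,2\nu s)$ give to each interval differ by at most $2n^{-\delta_1}$. Both measures give mass $O(n^{-\delta_1})$ to the rest of the line. Since $\|\xi_k\|_\infty\prec n^{1/4}$, it follows that
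$$
\|P^\theta\xi_k-G_s\xi_k\|_\infty\prec n^{(1-\varepsilon)/4}+n^{1/4+\varepsilon-\delta_1}.
$$
By \eqref{eq:interpolation}, the lemma holds with $\delta_2:=\varepsilon/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
Taking expectations in Lemma \ref{lem:linear} gives $m_{k+s}=m_k+m_s+O_\prec(n^{1/4-\delta_2})$. By \eqref{eq:telescope} this proves that $m_n=\gamma n+O(n^{1/4-c})$. It also shows that
\begin{equation}\label{eq:recursion}
\|\xi_{k+s}-G_s\xi_k-(U-m_s)\|_\infty\prec n^{1/4-\delta_2}.
\end{equation}

We now fix $s:=\lceil n^{1-\delta_2/2}\rceil$ and put $\zeta_j:=T_{js,(j-1)s}Q-Q-m_s$. These are independent copies of $\xi_s$, and $\|\zeta_j\|_\infty\prec s^{1/4}$ by \eqref{eq:sup}. For $2s\leq k\leq n$ we apply \eqref{eq:recursion} to $J_k:=\lfloor k/s\rfloor-1\leq n^{\delta_2/2}$ blocks of length $s$ and to a final block of length in $[s,2s)$. The noise term of the final block is $O_\prec(s^{1/4})$. We obtain
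\begin{equation}\label{eq:sum}
\Big\|\xi_k-\sum_{j=1}^{J_k}G_{k-js}\zeta_j\Big\|_\infty\prec n^{1/4-\delta_2/8}.
\end{equation}
For $k<2s$ the sum is empty and the same bound follows from \eqref{eq:sup}.

Let $R(z):=\Cov(\zeta_1(0),\zeta_1(z))$, so that $\|R\|_\infty\prec\sqrt s$. By Lemma \ref{lem:apriori}(iv), resampling the Poisson processes at distance more than $\sqrt s\,(\log n)^C$ from $z$ changes $\zeta_1(z)$ by a negligible amount in $L^2$. Hence $R(z)$ is negligible for $2\sqrt s\,(\log n)^C<|z|\leq n^3/2$. Put
$$
\chi_n:=\frac1s\int_{-n^3/2}^{n^3/2}R(z)\,\dint z\prec1 .
$$
We have $\|\partial_xp_t\|_\infty\leq C/t$. For $s\leq a,b\leq n$ and $|x|,|x'|\leq n$ this gives
$$
\Cov\big(G_a\zeta_1(x),G_b\zeta_1(x')\big)=\int_\RR p_{a+b}(x-x'-z)R(z)\,\dint z=s\chi_n\,p_{a+b}(x-x')+O_\prec\Big(\frac{s^{3/2}}{a+b}\Big).
$$
We take $a=k-js$ and $b=k'-js$ and sum over $j$. The errors add up to $O_\prec(\sqrt s)$. Since $\|p_t\|_\infty\leq Ct^{-1/2}$ and $\|\partial_tp_t\|_\infty\leq Ct^{-3/2}$, replacing the resulting Riemann sum by an integral costs another $O_\prec(\sqrt s)$. With \eqref{eq:sup} and \eqref{eq:sum} we conclude that, for $k,k'\leq n$ and $|x|,|x'|\leq n$,
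\begin{equation}\label{eq:cov}
\Cov\big(u_k(x),u_{k'}(x')\big)=\chi_n\int_0^{\min(k,k')}p_{k+k'-2r}(x-x')\,\dint r+O(n^{1/2-c}).
\end{equation}

This relation also holds in the original model, where its left-hand side does not depend on $n$. In particular,
$$
\Var u_k(0)=\chi_n\sqrt{k/(2\pi\nu)}+O(n^{1/2-c}),\qquad k\leq n.
$$
Comparing this formula for $n$ and for $n'\in[n,2n]$, both with $k=n$, gives $\chi_{n'}=\chi_n+O(n^{-c})$. Hence $\chi_n=\chi+O(n^{-c})$ for a constant $\chi$. This proves the variance asymptotics, and $\chi>0$ by Theorem \ref{thm:lower}.

By \eqref{eq:cov}, applied with $n$ replaced by a fixed multiple of $n$, the covariances of the rescaled field converge to those of $Z$. By \eqref{eq:sum}, every linear combination of finitely many of its values is, up to an error tending to zero in $L^2$, a sum of independent centred random variables of size $O_\prec(n^{-\delta_2/8})$. Lindeberg's theorem gives the convergence of the finite-dimensional distributions.

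It remains to consider the increments of the mean. Put $D_j:=H_j-T_{j,1}Q$, so that $\EE D_j(0)=m_j-m_{j-1}$ up to a negligible error, and let $n=2k$. We apply \eqref{eq:modulus} to the layers $2,\ldots,k$. Since $\|\xi_1\|_\infty\prec1$, this gives $D_k(x)-D_k(0)\prec n^{-\delta_1}+|x|/\sqrt n$. Let $1\leq t\leq\sqrt n$. By \eqref{eq:key}, the value $D_{k+t}(0)$ lies between two averages of $D_k$. They are taken with respect to the optimal martingales for $H_k$ and for $T_{k,1}Q$, run for $t$ steps from $0$. By Proposition \ref{prop:regularity} and Lemma \ref{lem:apriori}(iii), both martingales have mean displacement $O_\prec(\sqrt t)$. Hence
$$
m_{k+t}-m_{k+t-1}=m_k-m_{k-1}+O_\prec(n^{-\delta_1}).
$$
The average of the left-hand side over $1\leq t\leq\sqrt n$ is $\gamma+O(n^{-1/4})$. This completes the proof.
\end{proof}

We finally translate the results into the language of peeling. For $\beta=0$ let $N(h):=\max\{n\colon u_n(0)<h\}$ be the number of layers below the point $(0,h)$. Up to normalization, this is the depth function of the cell problem in \cite{CS}.

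\begin{corollary}\label{cor:depth}
Let $\beta=0$ and $h\to\infty$. If $d\geq3$, then $|N(h)-h/\gamma|\leq(\log h)^C$ with probability tending to one. If $d=2$, then
$$
h^{-1/4}\big(N(h)-h/\gamma\big)\overset{d}{\longrightarrow}\cN\big(0,\sigma^2\gamma^{-5/2}\big),
$$
and the intensity of the vertices of $\cD_{0,n}$ converges to $c_{2,0}\gamma$ as $n\to\infty$.
\end{corollary}

\begin{proof}
Since $N(h)\geq n$ if and only if $u_n(0)<h$, the statements on $N(h)$ follow from Theorems \ref{thm:upper} and \ref{thm:clt}. A point $(v,h)$ added to $\eta_n$ becomes a vertex if and only if $h<u_n(v)-u_{n-1}(v)$. By the Mecke formula, the vertex intensity of $\cD_{0,n}$ therefore equals $c_{d,0}(m_n-m_{n-1})$.
\end{proof}

\begin{remark}\label{rem:open}
For $d\geq3$ our bounds determine the fluctuation exponent, but not the power of the logarithm. The Edwards--Wilkinson equation suggests that $\Var u_n(0)$ has order $\log n$ for $d=3$ and is bounded for $d\geq4$. We have not proved this. All results above concern the model in the half-space. For the peeling of a bounded convex body the exact concavity behind \eqref{eq:key} is not available, and the transfer to that setting would need an additional argument.
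\end{remark}

\end{document}
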